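\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{conj}{Strong Arnold Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\supp}{supp}

\title{Merging Fixed Points, the Hofer Norm and the Arnold Conjecture on $T^{2n}\times\CP^m$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We show that the least number of contractible $1$-periodic orbits of a Hamiltonian system on $T^{2n}\times\CP^m$, $n,m\geq1$, is $\max\{3,m+1\}$. The strong Arnold conjecture predicts at least $2n+m+1$ such orbits, and so it fails on each of these manifolds. More precisely, among the Hamiltonians whose Hofer norm is less than $k$ times the area of a projective line, the least number is $\max\{3,m+1,\lceil(2n+m+1)/k\rceil\}$ for every positive integer $k$. The lower bound $3$ comes from a parity restriction on local Floer homology. The examples come from a theorem that merges fixed points of equal action by a Hofer-small perturbation, in all dimensions from four on and under a sharp condition on their indices.
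\end{abstract}

\section{Introduction}

A Hamiltonian system which is autonomous and slow enough has one $1$-periodic orbit for each critical point of its Hamiltonian, and no others. Arnold asked whether a general system can ever have fewer. To fix notation, let $(W,\omega)$ be a closed symplectic manifold and $H:\R/\Z\times W\to\R$ a smooth function. It generates diffeomorphisms $\phi_H^t$ by
\begin{equation}\label{flow}
\frac{d}{dt}\phi_H^t=X_{H_t}\circ\phi_H^t,\qquad \phi_H^0=\mathrm{id},\qquad \omega(X_{H_t},\cdot)=dH_t,
\end{equation}
and the fixed points of $\phi_H^1$ correspond to the $1$-periodic orbits. We consider the conjecture in the following form, which allows degenerate orbits.

\begin{conj}
The number of contractible $1$-periodic orbits of \eqref{flow} is at least the minimal number of critical points of a smooth function on $W$.
\end{conj}

\noindent
Conley and Zehnder \cite{CZ} proved this on $T^{2n}$, where the bound is $2n+1$, and Fortune \cite{Fo} proved it on $\CP^m$, where it is $m+1$. Starostka and Waterstraat \cite{SW} gave a short proof for the torus by means of the $E$-cohomological Conley index, and they singled out $T^{2n}\times\CP^m$ as an open case. Here the cup-length shows that the conjecture requires at least $2n+m+1$ orbits. The best bound known for all Hamiltonians is $m+1$, due to Oh \cite{Oh}. The full number $2n+m+1$ was obtained by Schwarz \cite{Sc} if the Hofer norm of $H$ is less than the area $a$ of a projective line, and by Asselle and Starostka \cite{AS} with Conley index methods under a different smallness assumption. Gong \cite{Go} gave a lower bound that decreases as the norm grows.

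The conjecture is now known to be false in general. There are counterexamples on the quadric threefold \cite{OAI}, on $S^2\times S^2$ \cite{Ji} and on several flag varieties \cite{BK}. Jiao and Yuan \cite{JY} found Hamiltonian diffeomorphisms with one or two fixed points on many manifolds which carry a sphere class of Chern number zero and small positive area. There is no such class in $T^{2n}\times\CP^m$, and none of these examples decides the question there.

In this paper we settle it by computing the optimal bound. For all $n,m\geq1$, all constant symplectic forms on the torus and all $a>0$, the least number of contractible $1$-periodic orbits on $T^{2n}\times\CP^m$ is
\[
\max\{3,m+1\}.
\]
So Oh's bound is sharp for $m\geq2$, it can be improved by exactly one for $m=1$, and the dimension of the torus plays no role. We also describe how the Conley--Zehnder type bound is lost as the Hamiltonian grows. Among the Hamiltonians of Hofer norm less than $ka$, $k=1,2,\dots$, the least number is
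\[
\max\Big\{3,\ m+1,\ \Big\lceil\frac{2n+m+1}{k}\Big\rceil\Big\}.
\]
The threshold $a$ in Schwarz's theorem cannot be raised. If the torus is not too small, for instance if it is the standard one and $a=1$, our examples have no non-contractible orbits either. Of the three lower bounds in the last formula, the second is Oh's and the third is that of Schwarz and Gong. The first one and all the examples are new.

Our argument has three ingredients. Firstly, if the local Floer homology of a fixed point is spread over the widest possible range of degrees, then the parity of these degrees is determined. This rules out two orbits on $T^{2n}\times S^2$. Secondly, we write down Hamiltonians for which the action gaps on the torus are in resonance with a rotation of $\CP^m$, so that only a few action values remain modulo $a$. Thirdly, we merge the fixed points which share an action value.

The merging of critical points of functions goes back to Takens \cite{Ta}, and invariant trees were collapsed in the $C^0$ counterexample of Buhovsky, Humili\`ere and Seyfaddini \cite{BHS}. The closest earlier result is the smooth merging statement of Jiao and Yuan \cite[Prop.~2.6 and 2.8]{JY}. In dimension at least six, and when there are no non-contractible orbits, it could be applied to our resonant Hamiltonians to obtain the examples without the bounds on their norm. We prove a version that also covers dimension four, allows one more value of the index, and uses a perturbation of arbitrarily small Hofer norm.

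Section 2 collects the tools and states the merging theorem. The results on $T^{2n}\times\CP^m$ are stated and proved in Section 3, together with an extension to products $M\times\CP^m$. The proof of the merging theorem is independent of the rest and is given in Section 4.

\section{Spectral Invariants and the Merging of Fixed Points}

\subsection{Actions and Indices}\label{sec-conv}

Let $(W,\omega)$ be closed, connected and of dimension $2d$. All Hamiltonians are smooth, and the Hofer norm is
\[
\|H\|=\int_0^1(\max H_t-\min H_t)\,dt .
\]
A Hamiltonian on $[0,1]\times W$ can be made $1$-periodic by a reparametrisation of time, which changes none of the quantities below. We write $H*K$ for the concatenation that runs first $H$ and then $K$. Its time-one map is $\phi_K^1\phi_H^1$ and its norm is $\|H\|+\|K\|$.

Let $\cP(H)\subset\Fix(\phi_H^1)$ be the set of points whose orbit is contractible. A capped orbit $\bar x$ consists of $x\in\cP(H)$ and a homotopy class of discs $v$ bounded by its orbit. Its action is
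\[
\cA_H(\bar x)=\int v^*\omega+\int_0^1H_t(\phi_H^t(x))\,dt .
\]
If $x$ is nondegenerate, $\mu(\bar x)$ denotes the Conley--Zehnder index. It is normalised so that a critical point of Morse index $i$ of a $C^2$-small Morse function has index $i-d$ for the constant capping. Attaching a sphere $A$ to the capping adds $\omega(A)$ to the action and $2c_1(A)$ to the index.

We use the following standard facts \cite{SZ}. The symplectic matrices without eigenvalue $1$ form two components, which are distinguished by the sign of $\det(I-\cdot)$, and $\det(I-D\phi_H^1(x))$ has sign $(-1)^{\mu(\bar x)+d}$. The index of a symplectic path is unchanged by homotopies during which the end point never has eigenvalue $1$. The indices of two paths with the same end point differ by twice the Maslov index of the loop that they form.

\subsection{Spectral Invariants and Local Floer Homology}

In this subsection $W=T^{2n}\times\CP^m$ and $d=n+m$. The torus $\R^{2n}/\Z^{2n}$ carries a constant symplectic form, and $\CP^m$ carries the Fubini--Study form for which a line has area $a$. A line generates $\pi_2(W)$ and has Chern number $m+1$. Hence $W$ is monotone, and the cappings of a given orbit correspond bijectively, via their actions, to a coset of $a\Z$.

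We use coefficients in $\Z_2$. Let $t_1,\dots,t_{2n}\in H_{2d-1}(W)$ be Poincar\'e dual to the standard basis of $H^1(T^{2n})$, and let $u=[T^{2n}\times\CP^{m-1}]$. In quantum homology $u^{m+1}=Q[W]$, where $Q$ is the Novikov variable, and the products
\[
\alpha_{i,j}=t_1\cdots t_i\,u^j,\qquad 0\leq i\leq 2n,\quad j\geq0,
\]
are non-zero of degree $2d-i-2j$ (see \cite[Ch.~11]{MS}). Note that $\alpha_{0,0}=[W]$ and $\alpha_{2n,m}=[pt]$. Let $c_{i,j}$ be the spectral invariant of $H$ for the class $\alpha_{i,j}$. We denote by $HF_*(\bar x)$ the local Floer homology of an isolated capped orbit, graded by $\mu$. The next proposition is a special case of the known properties of spectral invariants; see \cite[\S2]{GG18} for a summary, \cite[Lemma 3.2]{GG12} for (a) and \cite[Prop.~6.2]{GG09} for (b).

\begin{prop}\label{prop-spectral}
If $\cP(H)$ is finite, then
\begin{itemize}
\item[(a)] $c_{i,j}$ is the action of a capped orbit $\bar x$ with $HF_{d-i-2j}(\bar x)\neq0$;
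\item[(b)] $c_{i,j}$ is strictly decreasing in $i$ and in $j$;
\item[(c)] $c_{i,j+m+1}=c_{i,j}-a$ and $c_{0,0}-c_{2n,m}\leq\|H\|$.
\end{itemize}
\end{prop}

\noindent
The improvement of Oh's bound rests on the following observation.

\begin{lemma}\label{lem-parity}
Let $d\geq2$ and let $\bar x$ be an isolated capped orbit. If $HF_l(\bar x)\neq0$ and $HF_{l'}(\bar x)\neq0$, where $l'-l\geq2d-2$, then $l\equiv l'\equiv d+1\pmod 2$.
\end{lemma}

\begin{proof}
Let $2d_0$ be the algebraic multiplicity of the eigenvalue $1$ of $D\phi_H^1(x)$. By \cite[\S\S3--4]{GG10}, there are a function $F$ on $\R^{2d_0}$ with an isolated critical point at $0$ and an integer $\sigma$ such that
\[
HF_*(\bar x)\cong HM_{*+d_0-\sigma}(F,0),
\]
where the right hand side is local Morse homology. Moreover, if $d_0=d$, then $\sigma$ is the mean index of $\bar x$, which is even in this case.

The local Morse homology of a local extremum is concentrated in one degree, and that of any other isolated critical point lies in the degrees $1,\dots,2d_0-1$ (see \cite[Ch.~8]{MW}). So the assumption forces $d_0=d$, $l+d-\sigma=1$ and $l'+d-\sigma=2d-1$. The claim follows as $\sigma$ is even.
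\end{proof}

\subsection{The Merging Theorem}

We now return to a general $W$ and state our main tool.

\begin{theorem}\label{thm-merge}
Let $\dim W=2d\geq4$ and let $\Fix(\phi_H^1)$ be finite. Let $x_1,\dots,x_r\in\cP(H)$ be distinct and nondegenerate. Suppose that there are cappings and an integer $\ell$ such that
\begin{equation}\label{eq-window}
\cA_H(\bar x_1)=\dots=\cA_H(\bar x_r)\qquad\text{and}\qquad|\mu(\bar x_i)-2\ell|\leq d-1,\quad i=1,\dots,r.
\end{equation}
Then for every $\eps>0$ there is a Hamiltonian $K$ with $\|K\|<\eps$ such that
\[
\Fix(\phi_K^1\phi_H^1)=\Fix(\phi_H^1)\setminus\{x_2,\dots,x_r\}.
\]
Moreover, $dK_t(x_1)=0$ for all $t$, and $K$ vanishes near all fixed points of $\phi_H^1$ other than $x_1,\dots,x_r$.
\end{theorem}

\noindent
In particular $x_1\in\cP(H*K)$, and the remaining fixed points keep their orbits, actions and indices. So the theorem can be applied to several groups of points in turn. The proof is given in Section \ref{sec-proof}.

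\section{The Arnold Conjecture on $T^{2n}\times\CP^m$}

Throughout this section $n,m\geq1$ and $d=n+m$, and a line in $\CP^m$ has area $a>0$. We call an integer $N$ \emph{admissible} if
\[
\max\{3,m+1\}\leq N\leq 2n+m+1 .
\]

\begin{theorem}\label{thm-main}
Let $T^{2n}$ carry any constant symplectic form, and let $W=T^{2n}\times\CP^m$.
\begin{itemize}
\item[(i)] Every Hamiltonian on $W$ has at least $\max\{3,m+1\}$ contractible $1$-periodic orbits.
\item[(ii)] For every admissible $N$ and every $\eps>0$ there is a Hamiltonian $H$ on $W$ with exactly $N$ contractible $1$-periodic orbits and
\[
\|H\|<\frac{2n+m}{N}\,a+\eps .
\]
If the form on $\R^{2n}/\Z^{2n}$ is the standard one and $a<N/2$, then $H$ can be chosen without any further $1$-periodic orbits.
\item[(iii)] For every integer $k\geq1$, the least number of contractible $1$-periodic orbits of a Hamiltonian with $\|H\|<ka$ is
\[
N_k=\max\Big\{3,\ m+1,\ \Big\lceil\frac{2n+m+1}{k}\Big\rceil\Big\}.
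\]
\end{itemize}
\end{theorem}

\noindent
The choice $N=2n+m$ in (ii) shows that the conjecture, which holds for $\|H\|<a$, already fails for Hamiltonians of norm less than $a+\eps$. If $a$ is small, then the torus can be replaced by any closed symplectic manifold, and the bound on the norm improves.

\begin{theorem}\label{thm-general}
Let $M$ be a closed connected symplectic manifold of dimension $2n$. There is $a_0>0$ such that for all $a<a_0$, all $m\geq1$, all admissible $N$ and all $\eps>0$ there is a Hamiltonian $H$ on $M\times\CP^m$ for which $\phi_H^1$ has exactly $N$ fixed points, all with contractible orbits, and
\[
\|H\|<\Big\lfloor\frac{2n+m}{N}\Big\rfloor a+\eps .
\]
\end{theorem}

\begin{cor}\label{cor}
Let $a<a_0$.
\begin{itemize}
\item[(i)] If $M$ is symplectically aspherical and $m\geq2$, then the least number of fixed points of a Hamiltonian diffeomorphism of $M\times\CP^m$ is $m+1$.
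\item[(ii)] If $M=T^{2n}$ and $E>0$ is any real number, then the least number of fixed points of $\phi^1_H$ among the Hamiltonians with $\|H\|<E$ is $N_{\lceil E/a\rceil}$.
\end{itemize}
\end{cor}

\noindent
Like the theorem of Conley and Zehnder, Theorem \ref{thm-main} counts contractible orbits, and for these it holds for all $a$. When $a$ is large, our examples may have non-contractible orbits as well. We do not know whether these can be avoided.

\subsection{Resonant Hamiltonians}

Let $P_0,\dots,P_m\in\CP^m$ be the coordinate points and $h_j(z)=|z_j|^2/|z|^2$. Each function $ah_j$ generates a circle action of period one. So if
\begin{equation}\label{eq-rotation}
s_0<s_1<\dots<s_m<s_0+a,
\end{equation}
then the time-one map of $\sum_js_jh_j$ fixes exactly the points $P_j$. They are nondegenerate, and with the constant capping they have action $s_j$ and index $2j-m$.

\begin{defi}
A Hamiltonian $H$ on $M\times\CP^m$ is \emph{$N$-resonant} if $\Fix(\phi_H^1)$ is finite and there are a Morse function $f$ on $M$ and a map $\Lambda:\Z\to\R$ with $\Lambda(l+N)=\Lambda(l)+a$ such that the following holds. The set $\cP(H)$ consists of the points $(y,P_j)$, where $y$ is a critical point of $f$. Their orbits are constant and nondegenerate, and if $y$ has Morse index $i$, then for the constant capping
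\[
\cA_H(y,P_j)=\Lambda(i+j),\qquad \mu(y,P_j)=i+2j-d .
\]
\end{defi}

\begin{lemma}\label{lem-resonant}
Let $N$ be admissible, $H$ an $N$-resonant Hamiltonian and $\eps>0$. Then there is a Hamiltonian of norm less than $\|H\|+\eps$ which has exactly $N$ contractible $1$-periodic orbits and the same number of non-contractible ones as $H$.
\end{lemma}

\begin{proof}
We sort the points $(y,P_j)$ into classes by the residue of $i+j$ modulo $N$. As $M$ is symplectic, $f$ has critical points of every even index up to $2n$. Since $m\geq1$, the sum $i+j$ takes all values from $0$ to $2n+m$, and so there are exactly $N$ classes.

Fix a residue $c$. If $i+j=c+eN$, we attach $-e$ times a line to the constant capping. The resulting capped orbit has action $\Lambda(c)$ and index $i+2j-2e(m+1)-d$. Now take two points of this class, and denote by $\Delta i$, $\Delta j$, $\Delta e$, $\Delta\mu$ the differences of their data, ordered so that $\Delta e\geq0$. Then
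\begin{equation}\label{eq-diff}
\Delta i+\Delta j=N\Delta e,\qquad
\Delta\mu=\Delta i+2\Delta j-2(m+1)\Delta e=2(N-m-1)\Delta e-\Delta i .
\end{equation}
If $\Delta e=0$, then $|\Delta\mu|=|\Delta j|\leq m\leq 2d-3$. If $\Delta e\geq1$, the two expressions for $\Delta\mu$ give
\[
\Delta\mu\leq 2n+2m-2(m+1)\leq 2d-4,\qquad
-\Delta\mu\leq 2n-2(N-m-1)=2d+2-2N\leq 2d-4,
\]
where we have used $N\geq m+1$ and $N\geq3$. Hence the indices in the class lie in an interval $[\mu_0,\mu_0+2d-3]$ with $\mu_0\in\Z$. One of the numbers $\mu_0+d-2$ and $\mu_0+d-1$ is even, and \eqref{eq-window} holds with this number as $2\ell$. We now apply Theorem \ref{thm-merge} to the $N$ classes one after the other.
\end{proof}

\noindent
On the torus, resonance can be achieved for every value of $a$.

\begin{lemma}\label{lem-torus}
For $N\geq m+1$ and $\eps>0$ there is an $N$-resonant Hamiltonian on $T^{2n}\times\CP^m$ of norm less than $(2n+m)a/N+\eps$. If the torus is the standard one and $a<N/2$, it can be chosen without non-contractible $1$-periodic orbits.
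\end{lemma}

\begin{proof}
Let $b=a/N$, and let $\vartheta:\R/\Z\to[0,1]$ be a surjective Morse function with two critical points. We denote by $y_1,\dots,y_{2n}$ the coordinates on the torus and set $f(y)=\sum_l\vartheta(y_l)$. The value of $f$ at a critical point is its Morse index. Let $G$ be the concatenation of the autonomous Hamiltonians $b\vartheta(y_1),\dots,b\vartheta(y_{2n})$, so that $\|G\|=2nb$.

The constant vector fields $X_l$ which are symplectically dual to $dy_l$ form a basis of $\R^{2n}$. The $l$-th flow preserves $y_l$ and translates by $b\vartheta'(y_l)X_l$. So the total displacement of a point in the universal cover is
\begin{equation}\label{eq-shear}
b\sum_{l=1}^{2n}\vartheta'\big(y_l^{(l)}\big)X_l,
\end{equation}
where $y^{(l)}$ is its position at the beginning of the $l$-th step. This vanishes only if all coefficients vanish. Hence the contractible orbits of $G$ are the constant ones at the critical points of $f$, and their action is $bf$.

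The same argument for the linearised flow shows that these orbits are nondegenerate for every $b>0$, and so their indices do not depend on $b$. For small $b$, the linearised flow stays within $O(b)$ of the identity, and its end point differs from that for the Hamiltonian $bf$ by $O(b^2)$. Therefore a critical point of Morse index $i$ has index $i-n$.

We set $H=G+b\sum_jjh_j$, which has norm $(2n+m)b$. As $mb<a$, the numbers $s_j=jb$ satisfy \eqref{eq-rotation}. So $\cP(H)$, the actions and the indices are as required, with $\Lambda(l)=lb$. The fixed points outside $\cP(H)$ form a compact set. By Sard's theorem, a $C^\infty$-small Hamiltonian perturbation supported near this set makes them nondegenerate, and it creates no contractible orbits. Then the fixed point set is finite.

Finally, for the standard form the $X_l$ are the standard basis vectors up to order and sign. If $b<1/2$, we can choose $\vartheta$ with $b|\vartheta'|<1$. Then \eqref{eq-shear} is never a non-zero integer vector, and no perturbation is needed.
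\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}

Part (ii) follows from Lemmas \ref{lem-resonant} and \ref{lem-torus}. For the lower bounds we may assume that $\cP(H)$ is finite, and we use Proposition \ref{prop-spectral}. The action values
\[
c_{0,0}>c_{0,1}>\dots>c_{0,m}>c_{0,m+1}=c_{0,0}-a
\]
represent $m+1$ different cosets of $a\Z$. So there are at least $m+1$ orbits, which proves (i) for $m\geq2$.

Now let $m=1$ and suppose that there are exactly two orbits. Then they account for the cosets of $c_{0,0}$ and $c_{0,1}$. Consequently, the action values which do not exceed $c_{0,0}$ are precisely $c_{0,0}>c_{0,1}>c_{0,2}>\dots$, and each of them belongs to exactly one capped orbit. As
\[
c_{0,0}>c_{1,0}>\dots>c_{2n,0}
\]
are action values as well, we have $c_{2n,0}=c_{0,j}$ for some $j\geq2n$. The capped orbit with this action has non-zero local Floer homology in the degrees $d-2j$ and $d-2n$. These differ by $2j-2n\geq2n=2d-2$, and they are both congruent to $d$ modulo $2$. This contradicts Lemma \ref{lem-parity}, and (i) is proved.

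For (iii), let $\|H\|<ka$. The $2n+m+1$ action values
\[
c_{0,0}>c_{1,0}>\dots>c_{2n,0}>c_{2n,1}>\dots>c_{2n,m}
\]
lie in an interval of length less than $ka$, and each orbit contributes at most $k$ of them. Together with (i), this shows that there are at least $N_k$ orbits. Conversely, $N_k$ is admissible and $(2n+m)/N_k<k$. So (ii) yields a Hamiltonian with $N_k$ contractible orbits and norm less than $ka$.\qed

\medskip\noindent
We remark that the index condition in Theorem \ref{thm-merge} is sharp. For $m=1$ and $N=2$, formula \eqref{eq-diff} shows that the indices in each class lie within distance $d-1$ of some integer. If we could allow an odd integer in place of $2\ell$ in \eqref{eq-window}, or $d$ in place of $d-1$, then Lemma \ref{lem-torus} would lead to a Hamiltonian on $T^{2n}\times S^2$ with two contractible orbits.

\subsection{Proof of Theorem \ref{thm-general} and Corollary \ref{cor}}

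Let $f:M\to[0,2n]$ be a self-indexing Morse function. We choose $a_0$ so small that, for $0<\lambda\leq2a_0$, the time-one map of $\lambda f$ fixes only the critical points, and these are nondegenerate with index equal to the Morse index minus $n$. This is possible because the periods of the non-constant orbits of $X_f$ are bounded away from zero \cite{Yo}.

Let $\Lambda:\R\to\R$ be smooth and such that
\[
0<\Lambda'\leq2a,\qquad \Lambda(l+N)=\Lambda(l)+a,\qquad \Lambda(0)=0,\qquad \Lambda(N-1)<\eps/2 .
\]
We consider the autonomous Hamiltonian
\[
H(y,z)=\sum_{j=0}^mh_j(z)\,\Lambda(f(y)+j),
\qquad\text{for which}\quad
\|H\|=\Lambda(2n+m)<\Big\lfloor\frac{2n+m}{N}\Big\rfloor a+\frac\eps2 .
\]
The functions $f,h_0,\dots,h_m$ Poisson commute, and so they are constant along each orbit. Hence the first component of an orbit follows the flow of $\lambda f$, where $\lambda=\sum_jh_j\Lambda'(f+j)\in(0,2a]$. The second one follows the flow of $\sum_js_jh_j$, where the numbers $s_j=\Lambda(f+j)$ satisfy \eqref{eq-rotation} as $m<N$. Therefore the fixed points of $\phi_H^1$ are the points $(y,P_j)$ with $df(y)=0$.

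If $y$ has Morse index $i$, then the Hessian of $H$ at $(y,P_j)$ is the direct sum of the Hessians of $\Lambda'(i+j)f$ and of $\sum_l\Lambda(i+l)h_l$. It follows that $H$ is $N$-resonant, and Lemma \ref{lem-resonant} proves Theorem \ref{thm-general}.

For part (i) of the corollary we take $N=m+1$. The matching lower bound for aspherical $M$ is due to Schwarz \cite[\S2.5]{Sc}. For part (ii) let $k=\lceil E/a\rceil$. The lower bound is Theorem \ref{thm-main}(iii). It is attained by Theorem \ref{thm-general}, since $\lfloor(2n+m)/N_k\rfloor a\leq(k-1)a<E$.\qed

\section{Proof of Theorem \ref{thm-merge}}\label{sec-proof}

We assume that $r\geq2$. We first construct a model on $\R^{2d}$ in which $r$ fixed points lie on an invariant line, and in which they can be merged within an arbitrarily thin neighbourhood of a segment. Then we change $H$ until its time-one map is conjugate to the model along this segment.

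In what follows, $\phi$ is the time-one map of the current Hamiltonian $H$. A \emph{modification} is the passage from $H$ to $H*K$, where $K$ vanishes near $\Fix(\phi)$ and $\Fix(\phi_K^1\phi)=\Fix(\phi)$. It changes neither the germs of $\phi$ at the fixed points nor their actions and indices. We speak of a \emph{small modification} if $\|K\|$ can be made arbitrarily small.

\subsection{The Model}

We use coordinates $(q,p,w)\in\R\times\R\times\R^{2d-2}$ with the symplectic form $dq\wedge dp+\omega'$, where $\omega'$ is the standard form in $w$. A real number $q$ is identified with the point $(q,0,0)$ of the \emph{axis}. Let
\[
f(q,p,w)=p\sin(\pi q)+\tfrac12\langle B(q)w,w\rangle,
\]
where $B$ is a smooth family of diagonal matrices which, near each integer, is constant with diagonal entries $\pm1$. By \eqref{eq-window}, we can require that $B(i)$ has $\mu(\bar x_i)-2\ell+d-1$ negative entries for $i=1,\dots,r$.

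The critical points of $f$ are the integers on the axis, and $i\in\{1,\dots,r\}$ has Morse index $\mu(\bar x_i)-2\ell+d$. The flow of $f$ is complete and preserves the axis, on which it is given by $\dot q=\sin(\pi q)$. The maps
\[
\sigma_\lambda(q,p,w)=(q,\lambda^2p,\lambda w),\qquad\lambda>0,
\]
multiply both $f$ and the symplectic form by $\lambda^2$, and so they commute with this flow.

We set $\Omega=\{2/3<q<r+1/3\}\subset\R^{2d}$. The next lemma is an instance of Takens' merging of critical points \cite{Ta}.

\begin{lemma}\label{lem-takens}
There is a smooth function $\tilde f$ which agrees with $f$ outside a compact subset of $\Omega$ and whose only critical point in $\Omega$ is $1$.
\end{lemma}

\begin{proof}
Let $S=[1,r]$. We choose a smooth function $\nu\geq0$ on $\R$ which vanishes exactly on $S$ and is at least $1$ outside $[3/4,r+1/4]$. Let $\beta:[0,\infty)\to[0,1]$ be smooth and non-decreasing, zero near $0$ and equal to $1$ on $[1,\infty)$. The functions
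\[
\rho_j=\beta\big(j(\nu(q)+p^2+|w|^2)\big),\qquad j\geq1,
\]
vanish near $S$ and are equal to $1$ outside a common compact convex set $V\subset\Omega$.

Let $X$ be the radial vector field centred at the point $1$. Let $\varrho\geq0$ be a smooth function which vanishes exactly on $S$ and equals $1$ outside $V$. Each orbit of $X$ in $\R^{2d}\setminus\{1\}$, and each orbit of $\varrho X$ in $\R^{2d}\setminus S$, crosses a large sphere around $1$ exactly once. Matching the two flows along this sphere gives a diffeomorphism $\Psi:\R^{2d}\setminus\{1\}\to\R^{2d}\setminus S$ which is the identity outside $V$.

The functions $(\rho_jf)\circ\Psi$ vanish near $1$, and so they extend smoothly to $\R^{2d}$. We choose numbers $c_j>0$ with sum $1$ which decrease so fast that
\[
\tilde f=\sum_jc_j\,(\rho_jf)\circ\Psi
\]
converges locally uniformly with all derivatives. Then $\tilde f=f$ outside $V$ and $d\tilde f(1)=0$.

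Away from $1$ we have $\tilde f=(\rho f)\circ\Psi$, where $\rho=\sum_jc_j\rho_j$ is smooth and positive off $S$. The vector field $Y=p\partial_p+\frac12w\partial_w$ satisfies $Yf=f$ and $Y\rho\geq0$. At a critical point of $\rho f$ outside $S$ we therefore have $0=Y(\rho f)=(\rho+Y\rho)f$. So $f=0$ there, and then $df=0$. As $f$ has no critical points in $\Omega\setminus S$, the lemma follows.
\end{proof}

\noindent
We fix a compact set $\Sigma\subset\Omega$ which contains $[1,r]$ and $\supp(\tilde f-f)$ in its interior. For $\kappa>0$ let $g^t$ and $\tilde g^t$ be the flows of $\kappa f$ and $\kappa\tilde f$, and put $g=g^1$, $\tilde g=\tilde g^1$. The isotopy $g^{1-t}\tilde g^tg^{-1}$ from the identity to $\tilde gg^{-1}$ is generated by
\[
L_t=\kappa(\tilde f-f)\circ g^{t-1},
\]
and $dL_t(1)=0$. We now fix $\kappa<1/30$ so small that $L$ is supported in $\Sigma$ and that $1$ is the only fixed point of $\tilde g$ in $\Sigma$. The latter is possible by \cite{Yo}. As an orbit of $\kappa f$, the point $i$ has Conley--Zehnder index
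\begin{equation}\label{eq-modelindex}
\mu(\bar x_i)-2\ell,\qquad i=1,\dots,r.
\end{equation}
We denote by $\tau$ the restriction of $g$ to the axis. It is increasing, it fixes exactly the integers, and it moves each point by less than $1/30$.

\subsection{Moving Germs and Arcs}

The first lemma is also proved in \cite[Lemma 2.3]{JY}. We include the argument to keep track of the norm.

\begin{lemma}\label{lem-germ}
Let $x$ be a nondegenerate fixed point of $\phi$, and let $\psi$ be a symplectic germ fixing $x$ such that $\det(I-D\psi(x))$ and $\det(I-D\phi(x))$ have the same sign. Then there is a Hamiltonian $K$, of arbitrarily small norm and supported arbitrarily close to $x$, such that $\phi_K^1\phi=\psi$ near $x$ and $\Fix(\phi_K^1\phi)=\Fix(\phi)$. Moreover, $K_t(x)=0$, $dK_t(x)=0$, and $x$ is nondegenerate for all $\phi_K^t\phi$.
\end{lemma}

\begin{proof}
We work in Darboux coordinates centred at $x$. By rescaling, each of the two germs is joined to its linear part, and the linear parts are joined by symplectic matrices without eigenvalue $1$. This gives a smooth path $\psi_t$ of symplectic germs from $\phi$ to $\psi$, for all of which $0$ is a nondegenerate fixed point. It is generated by Hamiltonians $F_t(z)=O(|z|^2)$.

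Let $\rho$ be a cut-off function which is $1$ near $0$. There are $c,C>0$ such that $|\psi_t^{-1}(z)-z|\geq c|z|$ near $0$, and such that the vector field of $\rho(z/\delta)F_t(z)$ is bounded by $C|z|$ for all small $\delta$. We divide $[0,1]$ into intervals $[t,t']$ with $e^{C(t'-t)}-1<c$. The flow $\theta$ of the cut-off Hamiltonian over such an interval moves each $z\neq0$ by less than $c|z|$.

Suppose that the current map $\phi$ agrees with $\psi_t$ near $0$. If $\delta$ is small, then $\phi^{-1}=\psi_t^{-1}$ on the support of $\theta$, and so $\theta(z)=\phi^{-1}(z)$ has no solution $z\neq0$ there. Hence $\theta\phi$ has the same fixed points as $\phi$, and it agrees with $\psi_{t'}$ near $0$. This step has norm $O(\delta^2)$, and finitely many steps prove the lemma.
\end{proof}

\noindent
A \emph{thick arc} over a compact interval $T$ of the axis is the germ along $T$ of a symplectic embedding into $W$. Two thick arcs $e_0,e_1$ \emph{differ only over} a compact interval $I$ in the interior of $T$ if they agree near the closure of $T\setminus I$. In this case $e_0|_I$ and the reverse of $e_1|_I$ form a loop, and the derivatives $De_0$ and $De_1$ form a symplectic frame of $TW$ along it.

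\begin{defi}
We call $e_0$ and $e_1$ \emph{balanced} if this loop bounds a disc of symplectic area zero over which the frame extends.
\end{defi}

\noindent
This does not depend on the choice of $I$. We parametrise such a disc as a smooth map $u:[0,1]\times I\to W$ with
\[
u(0,\cdot)=e_0,\qquad u(1,\cdot)=e_1,\qquad u(s,q)=e_0(q)\ \text{ for $q$ near }\partial I,
\]
and call $u$ a \emph{balanced homotopy}. The extension of the frame can be taken independent of $s$ for $q$ near $\partial I$. We say that $u$ is an \emph{isotopy} if each $u(s,\cdot)$, extended by $e_0$, is an embedding of $T$. As $2d\geq4$, a generic homotopy is an isotopy.

The next lemma is a form of Gromov's $h$-principle for isotropic arcs. A version without the bound on the norm is \cite[Lemma 2.7]{JY}, where the area is corrected as in the first half of Step 3 below.

\begin{lemma}\label{lem-arc}
Let $u$ be a balanced isotopy from $e_0$ to $e_1$ and let $\delta>0$. Then there is a Hamiltonian $K$ such that $\phi_K^1e_0=e_1$ near $T$, $\|K\|<\delta$, and each $K_s$ vanishes outside the $\delta$-neighbourhood of $u(\{s\}\times I)$.
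\end{lemma}

\begin{proof}
After a $C^0$-small change, $u$ is independent of $s$ near $0$ and $1$. By a \emph{family} we mean a smooth path $E_s$ of thick arcs over $T$ which starts at $e_0$, is independent of $s$ near $0$ and $1$, and agrees with $e_0$ near the closure of $T\setminus I$. A family is generated by Hamiltonians $K_s$ defined near $E_s(T)$, which we normalise to vanish near the left end. The function $k(s,q)=K_s(E_s(q))$ then satisfies $\partial_qk=\omega(\partial_sE_s,\partial_qE_s)$ along the axis.

\emph{Step 1: a family which covers $u$.} Define $k$ by integrating $\omega(\partial_su,\partial_qu)$ from the left end. Along the embedded arc $u(s,\cdot)$, the values $k(s,\cdot)$ and the covectors $\omega(\partial_su,\cdot)$ form a consistent $1$-jet. We extend it to a function $K_s$ on a tubular neighbourhood, affinely in the normal directions. The flow of $K_s$ carries the arc along $u$, and so it is defined near the arc for all $s\in[0,1]$. Composing it with $e_0$ gives a family with $E_s(q)=u(s,q)$.

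\emph{Step 2: arranging that $E_1=e_1$.} The germ $\theta=E_1^{-1}e_1$ fixes the axis pointwise and is the identity near the closure of $T\setminus I$. As $u$ is balanced, the loop $q\mapsto D\theta(q)$ is contractible in $\Sp(2d)$. Since $D\theta(q)$ fixes $\partial_q$, the $p$-component of $\theta$ has differential $dp$ along the axis. Therefore the symplectic germs $\sigma_\lambda^{-1}\theta\sigma_\lambda$ extend smoothly to $\lambda=0$. The limit has the form $(q,p+R_q(w),A(q)w)$, where $R_q$ is a quadratic form. Such a map is symplectic if and only if
\[
A(q)\in\Sp(2d-2)\qquad\text{and}\qquad R_q(w)=-\tfrac12\,\omega'(A'(q)w,A(q)w).
\]
The loop $A$ is contractible, because $\pi_1\Sp(2d-2)\to\pi_1\Sp(2d)$ is an isomorphism for $d\geq2$. Contracting it, we obtain a path $\theta_s$ from the identity to $\theta$ of symplectic germs which fix the axis pointwise and are the identity near the closure of $T\setminus I$. We replace $E_s$ by $E_s\theta_s$.

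\emph{Step 3: making $k$ small.} Let $\zeta=(\xi,\eta)$ be a map from $[0,1]\times I$ to a standard symplectic plane in $\R^{2d-2}$, with compact support in the interior of the square. The maps
\[
(q,p,w)\mapsto\big(q,\ p-\omega'(\partial_q\zeta(s,q),w),\ w+\zeta(s,q)\big)
\]
are symplectic. If $\zeta$ is $C^0$-small, precomposing $E_s$ with them gives a new family from $e_0$ to $e_1$, whose arcs $E_s(q,0,\zeta(s,q))$ are $C^0$-close to the old ones. From the identity $\omega'(\partial_s\zeta,\partial_q\zeta)=\partial_s(\xi\,\partial_q\eta)-\partial_q(\xi\,\partial_s\eta)$ we see that the new function $k$ is
\begin{equation}\label{eq-newk}
K_s\big(E_s(q,0,\zeta)\big)-\xi\,\partial_s\eta+\partial_s\int_{\min I}^q\xi\,\partial_q\eta\,dq .
\end{equation}
We use this twice. First let $J(s)=\int_0^sk(s',\max I)\,ds'$ be the area swept up to time $s$. It has compact support in $(0,1)$, as $u$ has area zero. We take
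\[
\xi=-J(s)\xi_0(q),\qquad\eta=b(s)\eta_0(q),
\]
where $b=1$ on $\supp J$, and $\xi_0,\eta_0$ are $C^0$-small and rapidly oscillating with $\int\xi_0\eta_0'\,dq=1$. By \eqref{eq-newk}, the new $k$ vanishes near the right end, and so it has compact support in the interior of the square.

Now we start again from this family. Let $b(s,q)$ be a cut-off function which is $1$ near $\supp k$. Let $z$ be a smooth $1$-periodic function which approximates a triangular wave, so that $\int_0^1|1-z'^2|$ is as small as we like. For a large integer $\nu$ we take
\[
\xi=\nu^{-1/2}k(s,q)\,z'(\nu s),\qquad\eta=\nu^{-1/2}b(s,q)\,z(\nu s).
\]
Then $\xi\,\partial_q\eta=0$ and $\xi\,\partial_s\eta=k\,z'(\nu s)^2$. So \eqref{eq-newk} differs from $k\,(1-z'(\nu s)^2)$ by a term which tends to zero uniformly as $\nu\to\infty$. We have found a family from $e_0$ to $e_1$ for which $k$ vanishes near both ends and $\int_0^1\max_q|k(s,q)|\,ds<\delta/4$.

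The Hamiltonians $K_s$ of this family vanish near the image of $T\setminus I$. We multiply them by cut-off functions which are $1$ near $E_s(T)$ and are supported in sufficiently thin neighbourhoods of these arcs. The result has the required properties.
\end{proof}

\noindent
We next move an arc without creating fixed points. In dimension four, the disc swept by the arc cannot be separated from its image under $\phi$ by general position. Instead we control the order in which it is swept.

\begin{lemma}\label{lem-move}
Let $e_0$ and $e_1$ be balanced thick arcs over $T$ which differ only over $I$. Suppose that $e_0(I)\cup e_1(I)$ is disjoint from $\Fix(\phi)$ and from $\phi^{-1}(e_0(I))$. Then there is a small modification with $\phi_K^1e_0=e_1$ near $T$.
\end{lemma}

\begin{proof}
Let $u$ be a balanced homotopy. As $2+1<2d$, we may assume that its image $D$ misses $\Fix(\phi)$, $\phi^{-1}(e_0(I))$ and $e_0(T\setminus I)$. Then the compact set $Z=D\cap\phi(D)$ is disjoint from $\Fix(\phi)$ and from $e_0(T)$.

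We choose finitely many functions, supported away from $\Fix(\phi)\cup e_0(T)$, whose Hamiltonian vector fields span $T_zW$ for all $z\in Z$, and span $T_zW\oplus T_{\phi(z)}W$ whenever $z,\phi(z)\in Z$. The latter is possible as $z\neq\phi(z)$. Composing $\phi$ with the time-one map of a small linear combination of these functions is a small modification, and this time-one map is the identity near $e_0(T)$. By Sard's theorem, we can choose the combination so that for the new $\phi$ the set
\[
\mathcal C=\{(\alpha,\beta)\in([0,1]\times I)^2:\ \phi(u(\alpha))=u(\beta)\}
\]
has the following properties.
\begin{itemize}
\item It is finite, and all its points $\alpha$, $\beta$ lie in the interior of the square. Indeed, there are $2d\geq4$ equations in four unknowns, and in at most three unknowns on the boundary.
\item There are no $\alpha,\beta,\gamma$ with $(\alpha,\beta)\in\mathcal C$ and $(\beta,\gamma)\in\mathcal C$. Indeed, these are $4d\geq8$ equations in six unknowns.
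\end{itemize}
So the first and the second components of the elements of $\mathcal C$ form disjoint finite sets in the interior of the square. We reparametrise $u$ by a diffeomorphism supported in the interior, so that the first set lies in $\{s<1/2\}$ and the second one in $\{s>1/2\}$. Then
\begin{equation}\label{eq-order}
\phi(u(s,q))\neq u(s',q')\qquad\text{whenever } s'\leq s .
\end{equation}
This condition is $C^0$-open, and so is the condition that $u$ misses $\Fix(\phi)$. Hence we may also assume that $u$ is an isotopy.

Let $K$ be given by Lemma \ref{lem-arc} for a small $\delta$. It vanishes near $\Fix(\phi)$. Suppose that $\phi_K^1\phi(y)=y$ but $\phi(y)\neq y$. The path $s\mapsto\phi_K^s(\phi(y))$ runs from $\phi(y)$ to $y$, and it is stationary while its distance from $u(\{s\}\times I)$ exceeds $\delta$. Let $s'\leq s$ be the first and the last time at which this distance is at most $\delta$. Then $\phi(y)$ is within $\delta$ of $u(\{s'\}\times I)$, and $y$ is within $\delta$ of $u(\{s\}\times I)$. For small $\delta$ this contradicts \eqref{eq-order} by compactness.
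\end{proof}

\subsection{Conjugation to the Model}

We choose Darboux charts $\jmath_i$ which map the point $i$ of the axis to $x_i$. By \eqref{eq-modelindex}, Lemma \ref{lem-germ} applies to the germs $\jmath_ig\jmath_i^{-1}$. So after a change of $H$ of arbitrarily small norm we have
\begin{equation}\label{eq-local}
\phi\jmath_i=\jmath_ig\quad\text{near } i,\qquad i=1,\dots,r.
\end{equation}
This change preserves the fixed point set, the actions and the indices.

We call a thick arc $\iota$ over an interval $T$ a \emph{conjugacy} if $\phi\iota=\iota g$ near $T\cap\tau^{-1}(T)$. All our intervals contain an integer. So for each non-integer $q\in T$, one of $\tau(q)$ and $\tau^{-1}(q)$ lies in $T$, and therefore $\iota(q)$ is not a fixed point of $\phi$.

\begin{prop}\label{prop-conj}
After small modifications, there is a conjugacy $\iota$ over $[1/2,r+1/2]$ with $\iota(i)=x_i$ for $i=1,\dots,r$.
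\end{prop}

\begin{proof}
The point $i$ is attracting for $\tau$ or for $\tau^{-1}$, with basin $(i-1,i+1)$. By \eqref{eq-local}, the map $\jmath_ig^l$ is therefore, for a suitable $l\in\Z$, a conjugacy over any given compact subinterval of this basin, with image as close to $x_i$ as we like. This remains true after modifications. In particular there is a conjugacy over $[1/2,3/2]$.

Suppose by induction that we have a conjugacy over $[1/2,i+1/2]$ which maps $1,\dots,i$ to $x_1,\dots,x_i$, where $i<r$. Its image misses $x_{i+1}$. So we can choose a second conjugacy, over $[i+1/8,i+3/2]$, which maps $i+1$ to $x_{i+1}$ and has image disjoint from that of the first.

We cut $T=[1/2,i+3/2]$ at $c=i+1/3$ into two closed intervals $T_0$ and $T_1$, labelled so that $\tau(c)\in T_1$. Let $\iota_0$ and $\iota_1$ be the two conjugacies, labelled so that $\iota_l$ is defined over $T_l$. Both are defined between $\tau^{-2}(c)$ and $\tau^2(c)$.

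\emph{Step 1: joining the two arcs.} By general position, there is a path from $\iota_0(c)$ to $\iota_1(c)$ which misses $\Fix(\phi)$, meets the two arcs only in its end points, and is disjoint from its image under $\phi$. Let $U$ be a neighbourhood of this path which misses $\Fix(\phi)$ and $\phi(U)$. We take it so thin that $\iota_0(q)$ and $\iota_1(q)$ can lie in $\overline U$ only if $q$ is strictly between $\tau^{-1}(c)$ and $\tau(c)$.

As $\Sp(2d)$ is connected, the germs of $\iota_0$ and $\iota_1$ at $c$ are joined by symplectic germs which move the image of $c$ along the path. We normalise the generating Hamiltonian to vanish at the moving point, and cut it off in a small ball around this point. This gives a Hamiltonian with compact support in $U$ and arbitrarily small norm, whose time-one map $\chi$ satisfies $\chi\iota_0=\iota_1$ near $c$.

Apart from $\iota_1(c)$, the arcs $\chi\iota_0(T_0)$ and $\iota_1(T_1)$ can meet only in a compact subset of $U\setminus\{\iota_1(c)\}$. We remove these intersections by a $C^\infty$-small Hamiltonian perturbation of $\chi$ supported there. Then
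\[
\iota=\chi\iota_0\ \text{ near }T_0,\qquad\iota=\iota_1\ \text{ near }T_1
\]
defines a thick arc over $T$. As $U\cap\phi(U)=\emptyset$, the map $\phi_1=\chi\phi$ has the same fixed points as $\phi$. So it arises from a small modification, whose Hamiltonian we denote by $H_1$.

\emph{Step 2: comparing $\phi_1\iota$ and $\iota g$.} Consider the thick arcs $e_0=\phi_1\iota$ and $e_1=\iota g$ over $T\cap\tau^{-1}(T)$. If $q\in T_1$, then $\iota_1(\tau(q))\notin\overline U$, and so
\[
e_0=\chi\iota_1g=\iota_1g=e_1\quad\text{near } q.
\]
If $q$ and $\tau(q)$ both lie in $T_0$, then $\iota_0(q)\notin\overline U$, and so
\[
e_0=\chi\phi\iota_0=\chi\iota_0g=e_1\quad\text{near } q.
\]
Hence $e_0$ and $e_1$ differ only over a compact interval $I$ which lies strictly between $\tau^{-1}(c)$ and $c$.

We check the disjointness assumptions of Lemma \ref{lem-move} for $\phi_1$. Note that $\phi_1^{-1}(e_0(I))=\iota(I)$ and $\iota(I)\subset U\cup\iota_0(I)$. So $\iota(I)$, and hence also $e_0(I)$, contains no fixed points. The set $e_1(I)=\iota_1(\tau(I))$ contains none either, and it misses $\iota(I)$ because $I\cap\tau(I)=\emptyset$. Finally,
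\[
\phi_1^{-1}(\iota(I))=\phi^{-1}(\iota_0(I))=\iota_0(\tau^{-1}(I))
\]
misses $U\cup\iota_0(I)$ and therefore $\iota(I)$. This means that $e_0(I)\cap\iota(I)=\emptyset$.

\emph{Step 3: $e_0$ and $e_1$ are balanced.} We may check this over $[i,i+1]$. The maps $\iota g^{1-s}$, followed by the maps $\phi_{H_1}^s\iota$, $s\in[0,1]$, deform $e_1$ into $e_0$. During this homotopy the end points $i$ and $i+1$ run through the orbits of $x_i$ and $x_{i+1}$. Attaching the two cappings gives a disc bounded by the loop formed by $e_1$ and $e_0$.

The first half of the homotopy stays in $\iota([i,i+1])$ and has no area. The second half has area
\[
\int_0^1\Big(H_1\big(s,\phi_{H_1}^s(x_{i+1})\big)-H_1\big(s,\phi_{H_1}^s(x_i)\big)\Big)\,ds .
\]
The capping of $x_{i+1}$ enters with a positive sign and that of $x_i$ with a negative sign. So the area of the disc is $\cA_{H_1}(\bar x_{i+1})-\cA_{H_1}(\bar x_i)$, which is zero by \eqref{eq-window}.

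The derivatives of the maps $\iota g^{1-s}$ and $\phi_{H_1}^s\iota$ extend the frames $De_1$ and $De_0$ over the homotopy. Along the side $q=j$, $j\in\{i,i+1\}$, they form a loop of frames. In the trivialisation given by the capping, this loop is the reversed linearised flow of $\kappa f$ at $j$ followed by the linearised flow of $H_1$ at $x_j$. By \eqref{eq-modelindex}, the indices of these two paths differ by $2\ell$. So the loop has the same Maslov index on both sides. After multiplying the frames by a suitable based loop in $\Sp(2d)$ which depends only on the homotopy parameter, they extend over both cappings. Hence $e_0$ and $e_1$ are balanced.

Lemma \ref{lem-move} now gives a small modification with $\phi_K^1\phi_1\iota=\iota g$ near $T\cap\tau^{-1}(T)$. So $\iota$ is a conjugacy over $T$ for the new map, and the induction is complete.
\end{proof}

\subsection{Conclusion of the Proof}

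Let $\iota$ be as in Proposition \ref{prop-conj}. Then $\phi^{-1}\iota=\iota g^{-1}$ on a neighbourhood of $[2/3,r+1/3]$. For small $\lambda$, the set $\sigma_\lambda(\Sigma)$ lies in this neighbourhood, and the only fixed points of $\phi$ in $\iota(\sigma_\lambda(\Sigma))$ are $x_1,\dots,x_r$. We define
\[
K_t=\lambda^2\,L_t\circ\sigma_\lambda^{-1}\circ\iota^{-1}
\]
on $\iota(\sigma_\lambda(\Sigma))$ and extend it by zero. Its norm is $O(\lambda^2)$, it satisfies $dK_t(x_1)=0$, and on this set its time-one map is $\iota\sigma_\lambda\,\tilde gg^{-1}\,\sigma_\lambda^{-1}\iota^{-1}$.

A point outside $\iota(\sigma_\lambda(\Sigma))$ is fixed by $\phi_K^1\phi$ if and only if it is fixed by $\phi$. For $z\in\Sigma$ we obtain, as $\sigma_\lambda$ commutes with $g$,
\[
(\phi_K^1\phi)^{-1}\big(\iota\sigma_\lambda(z)\big)=\iota\,g^{-1}\sigma_\lambda\,g\,\tilde g^{-1}(z)=\iota\sigma_\lambda\big(\tilde g^{-1}(z)\big).
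\]
So $\iota\sigma_\lambda(z)$ is a fixed point if and only if $\tilde g(z)=z$, that is, if and only if $z=1$. Therefore
\[
\Fix(\phi_K^1\phi)=\Fix(\phi)\setminus\{x_2,\dots,x_r\}.
\]
We have changed $H$ finitely many times. Each of the Hamiltonians used has arbitrarily small norm, has a critical point at $x_1$, and vanishes near the fixed points other than $x_1,\dots,x_r$. Their concatenation has all the properties stated in Theorem \ref{thm-merge}.\qed

\begin{thebibliography}{99}

\bibitem{AS} L. Asselle, M. Starostka, \emph{On the degenerate Arnold conjecture on $\mathbb T^{2m}\times\mathbb{CP}^n$}, arXiv:2411.19636.

\bibitem{BK} K. Blakey, R. Krutowski, \emph{On the strong Arnold conjecture for Grassmannians}, arXiv:2611.09694.

\bibitem{BHS} L. Buhovsky, V. Humili\`ere, S. Seyfaddini, \emph{A $C^0$ counterexample to the Arnold conjecture}, Invent. Math. 213 (2018), 759--809.

\bibitem{CZ} C. Conley, E. Zehnder, \emph{The Birkhoff--Lewis fixed point theorem and a conjecture of V.~I.~Arnold}, Invent. Math. 73 (1983), 33--49.

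\bibitem{Fo} B. Fortune, \emph{A symplectic fixed point theorem for $\mathbb{CP}^n$}, Invent. Math. 81 (1985), 29--46.

\bibitem{GG09} V. L. Ginzburg, B. Z. G\"urel, \emph{Action and index spectra and periodic orbits in Hamiltonian dynamics}, Geom. Topol. 13 (2009), 2745--2805.

\bibitem{GG10} V. L. Ginzburg, B. Z. G\"urel, \emph{Local Floer homology and the action gap}, J. Symplectic Geom. 8 (2010), 323--357.

\bibitem{GG12} V. L. Ginzburg, B. Z. G\"urel, \emph{Conley conjecture for negative monotone symplectic manifolds}, Int. Math. Res. Not. (2012), 1748--1767.

\bibitem{GG18} V. L. Ginzburg, B. Z. G\"urel, \emph{Hamiltonian pseudo-rotations of projective spaces}, Invent. Math. 214 (2018), 1081--1130.

\bibitem{Go} W. Gong, \emph{Degenerate symplectic fixed points and Gromov--Witten invariants}, arXiv:2507.04191.

\bibitem{Ji} H. Jiao, \emph{A smooth Hamiltonian diffeomorphism with two fixed points on $S^2\times S^2$}, arXiv:2609.33626.

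\bibitem{JY} H. Jiao, H. Yuan, \emph{Hamiltonian diffeomorphisms with one or two fixed points}, arXiv:2612.09909.

\bibitem{MW} J. Mawhin, M. Willem, \emph{Critical Point Theory and Hamiltonian Systems}, Springer, 1989.

\bibitem{MS} D. McDuff, D. Salamon, \emph{$J$-holomorphic Curves and Symplectic Topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem{Oh} Y.-G. Oh, \emph{A symplectic fixed point theorem on $T^{2n}\times\mathbb{C}P^k$}, Math. Z. 203 (1990), 535--552.

\bibitem{OAI} OpenAI, \emph{Three fixed points on the symplectic quadric threefold}, preprint, 2026, github.com/openai/math.

\bibitem{SZ} D. Salamon, E. Zehnder, \emph{Morse theory for periodic solutions of Hamiltonian systems and the Maslov index}, Comm. Pure Appl. Math. 45 (1992), 1303--1360.

\bibitem{Sc} M. Schwarz, \emph{A quantum cup-length estimate for symplectic fixed points}, Invent. Math. 133 (1998), 353--397.

\bibitem{SW} M. Starostka, N. Waterstraat, \emph{The $E$-cohomological Conley index, cup-lengths and the Arnold conjecture on $T^{2n}$}, arXiv:1708.09631.

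\bibitem{Ta} F. Takens, \emph{The minimal number of critical points of a function on a compact manifold and the Lusternik--Schnirelman category}, Invent. Math. 6 (1968), 197--244.

\bibitem{Yo} J. A. Yorke, \emph{Periods of periodic solutions and the Lipschitz constant}, Proc. Amer. Math. Soc. 22 (1969), 509--512.

\end{thebibliography}

\end{document}
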